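# Online Metric Matching: Optimal on Δ-ary HSTs, Near-Optimal on All Metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** In online metric matching, requests arrive in sequence and each must be given, at once and for good, one of $n$ known servers. The aim is to keep the total request-to-server distance small. Gor, Roy and Varadarajan recently gave a randomized $O(\log\Delta\log\log\Delta)$-competitive algorithm for $\Delta$-ary 2-HSTs. We obtain the optimal ratio $O(\log\Delta)$.

Our method extends beyond trees. On an arbitrary metric with $k\le n$ distinct server locations, it gives an expected competitive ratio of $O(\log k\log\log k)$ against an oblivious adversary. This improves the $O(\log^2 n)$ bound of Bansal, Buchbinder, Gupta and Naor, and is within a factor $O(\log\log k)$ of the $\Omega(\log k)$ lower bound. Both results come from one reassignment algorithm, in which agents with random valuations compete for servers through deferred acceptance.

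## 1 Introduction

An instance of *online metric matching* consists of $n$ servers placed in a metric space and a sequence of at most $n$ requests. Each request is revealed in turn and must be matched irrevocably to an unused server, at a cost equal to their distance. An algorithm is *$f$-competitive* if its expected cost is always at most $f\cdot\mathrm{OPT}$, where $\mathrm{OPT}$ is the cost of the best offline matching. Throughout, the adversary is oblivious: the requests are fixed before the algorithm makes its random choices.

Kalyanasundaram and Pruhs [KP93] and Khuller et al. [KMV94] showed that the best deterministic ratio is $2n-1$. Meyerson et al. [MNP06] obtained a randomized ratio of $O(\log^3 n)$ by embedding the metric into a hierarchically separated tree (HST). On the uniform metric, every randomized algorithm has ratio $\Omega(\log n)$ [MNP06].

Bansal et al. [BBGN14] gave an $O(\log n)$-competitive algorithm for 2-HSTs. They first design an algorithm that may reassign requests at a cost, and then convert it into an online algorithm. With the embedding of [FRT04], this yields $O(\log^2 n)$ on general metrics. Kalyanasundaram et al. [KPS23] state the analogous bound $O(\log^2 k)$ for $k$ server locations. The gap between $\log n$ and $\log^2 n$ is still described as a major open question in December 2026 [BGJ+26].

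For HSTs in which each node has at most $\Delta$ children, Gupta and Lewi [GL12] achieved ratio $O(\log\Delta)$, provided edge lengths shrink by a factor $\Omega(\log\Delta)$ per level. They deduced an $O(\log n)$ ratio for doubling metrics, with polynomial dependence on the dimension. Gor et al. [GRV26] treated $\Delta$-ary 2-HSTs by making reassignments more local, and obtained $O(\log\Delta\log\log\Delta)$.

### 1.1 Our Contribution

Our first result determines the competitive ratio in the setting of [GRV26].

**Theorem 1.** *There is a randomized online algorithm for metric matching on $\Delta$-ary 2-HSTs with expected competitive ratio $O(\log\Delta)$.*

This is optimal, because the uniform metric on $\Delta$ points is an HST of height one. Our main result concerns arbitrary metrics.

**Theorem 2.** *Suppose the servers occupy $k$ distinct locations of a metric space, and these locations have doubling dimension $\kappa$. There is a randomized online algorithm with expected competitive ratio $O(\log k\cdot\log(2+\kappa))$. In particular, the ratio is $O(\log k\log\log k)$ on every metric.*

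The $O(\log^2 n)$ bound is a product of two losses. One comes from the tree embedding. The other comes from searching the tree for servers that later requests will not take. We use a tree only to decide which requests may share servers. The search runs in the original metric, and the two losses no longer multiply.

Whether $O(\log k)$ is achievable on all metrics remains open. We make no attempt to optimize running time.

## 2 Notation and Preliminaries

Let $(X,d)$ be the metric on the $k\ge2$ server locations, scaled so that distinct points are at distance more than 1. We assume that requests arrive in $X$. Moving each request to its nearest server location displaces the requests by at most $\mathrm{OPT}$ in total, so removing this assumption turns a ratio $f$ into at most $2f+1$.

We identify requests and servers with their locations when convenient. The first $t$ requests form $R_t=\{r_1,\dots,r_t\}$, and $M^*$ is an optimal offline matching of all requests. We write $B(x,\rho)$ for the closed ball in $X$.

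We view multisets of points as integer vectors. For multisets $A,A'$ of equal size, $\|A-A'\|$ is the cost of a cheapest perfect matching between them. This is the transportation norm: it depends only on $A-A'$ and obeys the triangle inequality.

The *doubling dimension* $\kappa$ is the least positive integer such that every subset of $X$ can be partitioned into at most $2^\kappa$ sets of at most half its diameter. Clearly $\kappa\le\lceil\log_2k\rceil$.

A *2-HST* is a rooted tree with all leaves at the same depth, in which edge lengths halve from each level to the next one down. Servers and requests lie at leaves. Splitting a set of leaves among the children of their lowest common ancestor at least halves the diameter. So $\kappa\le\lceil\log_2\Delta\rceil$ on a $\Delta$-ary 2-HST.

**Hierarchies.** A *hierarchy* is a sequence $\mathcal P_0,\mathcal P_1,\dots$ of partitions of $X$, each refining the next, in which parts of $\mathcal P_i$ have diameter at most $2^i$. These parts are the *clusters of level $i$*. Clusters of different levels count as different even if they are equal as sets. Those of level 0 are singletons.

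A symmetric cost $c:X\times X\to\mathbb R_{\ge0}$ is *compatible* with the hierarchy if $c(x,x)=0$, and $c(x,y)>2^i$ whenever $\mathcal P_i$ separates $x$ and $y$.

**Fact 1** [FRT04]**.** *There is a random hierarchy such that $\tau(x,y)=\sum_{i:\,\mathcal P_i\text{ separates }x,y}2^i$ satisfies $\mathbb E[\tau(x,y)]=O(\log k)\,d(x,y)$ for all $x,y$.*

### 2.1 The Reassignment Framework

We use the framework of [BBGN14], with reassignments charged by distance as in [GRV26], but we record only which servers are occupied. After request $r_t$, a *reassignment algorithm* outputs a set $A_t$ of $t$ servers and pays $\|A_t-A_{t-1}-r_t\|$. It can be converted into an online algorithm of no greater cost (Appendix A.5).

### 2.2 Deferred Acceptance

Consider a finite set of *offers*, each naming one agent and one server. Each agent has a strictly ordered list of some of its offers. Each server strictly ranks all offers that name it.

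*Deferred acceptance* repeats the following step while possible. An agent with no offer currently held proposes the next offer on its list. The named server holds the best offer it has received so far and rejects all others.

**Fact 2** [HM05, HK14]**.** *The outcome does not depend on the order in which agents propose. Moreover, by submitting a different list, an agent cannot obtain an offer that precedes its outcome on its true list. Here being unmatched ranks just below the listed offers.*

This is order independence and strategyproofness for matching with contracts, in the case where every server has capacity one.

## 3 Our Algorithm for Metric Matching

Fix a hierarchy and a compatible cost $c$. The algorithm has a deterministic part, which decides how many servers each cluster needs, and a randomized part, which decides which servers it gets.

### 3.1 Levels and Slots

For $i\ge0$, let $M_t^i$ be the partial matching $M$ of $R_t$ to servers that minimizes
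$$c(M)+2^i\cdot(\text{number of unmatched requests}).$$
To break ties, give the possible edges fixed, distinct powers of two as secondary weights, and minimize the secondary weight. The minimizer is then unique. Let $S_t^i$ be its set of matched servers and $U_t^i$ its set of unmatched requests. We write $U^i$ for the latter set after the last request.

**Lemma 1.**

(a) *Every edge of $M_t^i$ has cost at most $2^i$ and lies inside a cluster of level $i$.*

(b) *If $t\le t'$ and $i\le i'$, then $S_t^i\subseteq S_{t'}^{i'}$ and $U_t^i\subseteq U_{t'}^i$.*

(c) *For $i\ge1$ we have $U_t^i\subseteq U_t^{i-1}$. The symmetric difference $M_t^{i-1}\oplus M_t^i$ consists of disjoint paths that pair $S_t^i\setminus S_t^{i-1}$ with $U_t^{i-1}\setminus U_t^i$.*

(d) $\sum_{i\ge0}2^i|U^i|\le2c(M^*)$.

The proof is in Appendix A.1. Define $Level_t(s)=\min\{i:s\in S_t^i\}$, or $\infty$ if there is no such $i$. As in [BBGN14], server levels never increase.

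For a cluster $C$ of level $i\ge1$, the *slots* of $C$ at time $t$ are the servers in $C$ whose level is exactly $i$. By Lemma 1, each slot $s$ is joined to its own request $r(s)\in U_t^{i-1}$ by a path $P_s$ inside $C$. The number of slots is
$$\sigma_t(C)=|U_t^{i-1}\cap C|-|U_t^i\cap C|.\tag{1}$$

The number of slots changes rarely, but their identities may change at every step. We therefore look for longer-lasting substitutes.

### 3.2 Agents and Covering Rules

Substitutes are found by *agents*, each of which searches a fixed region. We measure the difficulty of a region by a chaining condition, modeled on majorizing measures [Tal05].

**Definition 1.** A set $Q\subseteq X$ is *$W$-searchable* if there are finitely many *labels* $a$, with lengths $\delta_a>0$ and weights $h_a\ge1$, and a set of labels $L(y)$ for each $y\in Q$, such that:

- **(S1)** $\sum_a e^{-h_a}\le1$;
- **(S2)** for distinct $y,y'\in Q$, some $a\in L(y)\setminus L(y')$ has $\delta_a\ge d(y,y')$;
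- **(S3)** $\sum_{a\in L(y)}\sqrt{\delta_ah_a}\le\sqrt W$ for every $y\in Q$.

Subsets of a $W$-searchable set are $W$-searchable.

**Definition 2.** For $\beta\ge1$, a *$\beta$-covering rule* is a deterministic online procedure that sees only the servers, the hierarchy and the requests so far. It may create agents at any time. Each agent $z$ belongs permanently to a cluster $C$ of some level $i(z)\ge1$, and has a fixed $\beta2^{i(z)}$-searchable region $Q_z\subseteq C$.

At each time, the rule assigns the slots of each cluster to distinct agents of that cluster, with each slot lying in its agent's region. This assignment may change arbitrarily between steps. The *size* of the rule on an input is $Z=\sum_z2^{i(z)}$.

### 3.3 Algorithm in the Reassignment Model

**Valuations.** When an agent $z$ of level $i$ is created, take a fixed labeling of $Q_z$ with $W=\beta2^i$. Draw independent mean-one exponential variables $\xi_{z,a}$, and set
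$$v_z(y)=2^i+\sum_{a\in L(y)}\theta_a\xi_{z,a},\qquad\theta_a=\sqrt{W\delta_a/h_a}.\tag{2}$$

**Bids and claims.** There are two kinds of offers.

- A *bid* $(z,s,p)$ has a price $p\in\{0,\frac1n,\frac2n,\dots\}$. The list of $z$ begins with all bids having $s\in Q_z$ and $p\le v_z(s)$. They appear in decreasing order of *utility* $v_z(s)-p$, with ties broken by server index.
- A *claim* carries a time stamp. Claims are appended to the list as the algorithm runs.

A server ranks all claims above all bids. Among claims it prefers later stamps. Among bids it prefers higher prices, with ties broken by agent index.

**Suppliers.** At the end of a step, a *supplier* of cluster $C$ is either an agent of $C$ whose bid is held, or a server that holds a claim from an agent of $C$. The former *provides* the server holding its bid, and the latter provides itself. Each cluster keeps some of its suppliers *active*.

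> **Algorithm 1.** When request $r_t$ arrives:
>
> 1. Update the levels and slots, and run the covering rule.
> 2. For each slot $s$, append a claim on $s$ stamped $t$ to the list of the agent assigned to $s$.
> 3. For each server whose level has just become 0, create a *dummy* whose only offer is a claim on that server stamped $t$.
> 4. Continue deferred acceptance from its current state until it stops. Propose a claim only when no bid can be proposed.
> 5. In each cluster $C$ of positive level, discard the active suppliers that have ceased to be suppliers. Then activate or deactivate as few suppliers as possible so that exactly $\sigma_t(C)$ are active.
> 6. Output as $A_t$ the servers of level 0 together with the servers provided by active suppliers.

Dummies belong to no cluster, and sums over agents exclude them.

The algorithm is well defined. Each server is named by at most one claim with a given stamp, so a claim stamped $t$ cannot be rejected during step $t$. Every agent assigned a slot therefore ends the step with an offer held, and $C$ has at least $\sigma_t(C)$ suppliers.

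Distinct suppliers provide distinct servers. None of these has level 0, since such a server holds its dummy's claim forever. Summing (1) over clusters gives $|A_t|=t$.

## 4 Overview of Analysis

Appendix A proves the following bound.

**Theorem 3.** *With a $\beta$-covering rule of size $Z$, Algorithm 1 has expected cost $O(c(M^*)+\beta Z)$.*

There are two main costs. The first is the movement of agents as they are displaced. Agents influence one another, so the moment at which an agent is displaced depends on its own randomness. Strategyproofness removes this difficulty. Each agent receives its favorite bid from a shrinking *menu* that is independent of its valuation; see [GT22] for menus in matching mechanisms. A perturbed-leader argument in the style of Kalai and Vempala [KV05] then bounds the expected movement of a level-$i$ agent by $O(\beta2^i)$.

The second cost is $O(2^i)$ for each server claimed at level $i$. An agent resorts to a claim only after all its bids have failed, so a server has a high price when it is first claimed. As in an ascending auction [KC82], removing a server of price $p$ lowers the optimal welfare by about $p$. Hence the agents' valuations pay for all claims.

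On an HST an agent can afford to search its whole cluster, and Theorem 1 follows. In a general metric it cannot. Appendix B chooses smaller regions according to the local growth of balls. If a slot lies outside the region around its request, its path must cross scales at which balls grow quickly. We charge extra agents to nearby edges of $M^*$ in proportion to this growth. As in [FRT04], the growth telescopes over scales to $O(\log k)$.

## References

- [BBGN14] N. Bansal, N. Buchbinder, A. Gupta, J. Naor. A randomized $O(\log^2k)$-competitive algorithm for metric bipartite matching. *Algorithmica* 68, 2014.
- [BGJ+26] N. Bansal, S. Gollapudi, P. Jabbarzade, D. Panigrahi, M. Purohit, M. Roghani. A constant-competitive algorithm for stochastic online metric matching. arXiv:2612.12210.
- [FK26] C. Fan, M. Kang. Constant competitive ratios for stochastic online metric matching. arXiv:2611.40856.
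- [FMV26] J. Fakcharoenphol, P. Manurangsi, P. Vajanopath. $O(1)$-competitive stochastic online metric matching in general metrics. arXiv:2611.39159.
- [FRT04] J. Fakcharoenphol, S. Rao, K. Talwar. A tight bound on approximating arbitrary metrics by tree metrics. *JCSS* 69, 2004.
- [GL12] A. Gupta, K. Lewi. The online metric matching problem for doubling metrics. ICALP 2012.
- [GRV26] P. Gor, S. Roy, K. Varadarajan. Near-optimal online metric matching on Δ-ary HSTs. arXiv:2609.25292.
- [GT22] Y. Gonczarowski, C. Thomas. Structural complexities of matching mechanisms. arXiv:2212.08709.
- [HK14] D. Hirata, Y. Kasuya. Cumulative offer process is order-independent. *Economics Letters* 124, 2014.
- [HM05] J. Hatfield, P. Milgrom. Matching with contracts. *American Economic Review* 95, 2005.
- [KC82] A. Kelso, V. Crawford. Job matching, coalition formation, and gross substitutes. *Econometrica* 50, 1982.
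- [KMV94] S. Khuller, S. Mitchell, V. Vazirani. On-line algorithms for weighted bipartite matching and stable marriages. *Theoretical Computer Science* 127, 1994.
- [KP93] B. Kalyanasundaram, K. Pruhs. Online weighted matching. *Journal of Algorithms* 14, 1993.
- [KPS23] B. Kalyanasundaram, K. Pruhs, C. Stein. A randomized algorithm for online metric b-matching. *Operations Research Letters* 51, 2023.
- [KV05] A. Kalai, S. Vempala. Efficient algorithms for online decision problems. *JCSS* 71, 2005.
- [MNP06] A. Meyerson, A. Nanavati, L. Poplawski. Randomized online algorithms for minimum metric bipartite matching. SODA 2006.
- [NR17] K. Nayyar, S. Raghvendra. An input sensitive online algorithm for the metric bipartite matching problem. FOCS 2017.
- [PS23] E. Peserico, M. Scquizzato. Matching on the line admits no $o(\sqrt{\log n})$-competitive algorithm. *ACM Transactions on Algorithms* 19, 2023.
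- [Rag16] S. Raghvendra. A robust and optimal online algorithm for minimum metric bipartite matching. APPROX/RANDOM 2016.
- [Rag18] S. Raghvendra. Optimal analysis of an online algorithm for the bipartite matching problem on a line. SoCG 2018.
- [Tal05] M. Talagrand. *The Generic Chaining*. Springer, 2005.

# Appendix

## A Analysis of the Reassignment Algorithm

Throughout this appendix, the input, the hierarchy and $c$ are fixed.

### A.1 Nested Optima

Lemma 1 is a version, with penalties, of the nesting of optimal server sets used in [KP93, KMV94].

*Proof of Lemma 1.* Deleting an edge of cost above $2^i$ would improve $M_t^i$. Together with compatibility, this gives (a).

Let $M=M_t^i$ and $M'=M_{t'}^{i'}$, and let $P$ be a component of $M\oplus M'$. There are two cases.

1. *All requests of $P$ lie in $R_t$.* Exchange the edges of $P$ between $M$ and $M'$. This preserves their combined edge cost and secondary weight. It changes their combined penalty by $(|P\cap M'|-|P\cap M|)(2^{i'}-2^i)$. Both minimizers are unique, so this change is positive. Thus $i'>i$, and $P$ is an augmenting path for $M$.
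2. *$P$ contains a request outside $R_t$.* Then $P$ is a path starting at that request with an edge of $M'$. All its servers are matched in $M'$, and all its other requests are matched in $M$.

In neither case is a server matched in $M$ alone. If $i=i'$, only the second case occurs, so no request of $R_t$ is matched in $M'$ alone. This proves (b). If $t=t'$, only the first case occurs, which proves (c).

For (d), let $f(w)$ be the optimal value for all requests under penalty $w$. Then $0\le f(w)\le c(M^*)$. Evaluating the optimum for penalty $2^i$ under penalty $2^{i-1}$ gives $f(2^i)-f(2^{i-1})\ge2^{i-1}|U^i|$. Sum over $i\ge0$. ∎

### A.2 Bounding the Movement of an Agent

Let $V_z=\max_{y\in Q_z}v_z(y)$. If a bid of $z$ is held at the end of step $t$, let $y_t$ be the location of its server. Let $\mathrm{Move}(z)$ be the sum of $d(y_t,y_{t+1})$ over the steps for which both points are defined.

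**Lemma 2.** $\mathbb E[\mathrm{Move}(z)]\le\mathbb E[V_z]\le3\beta2^{i(z)}$.

*Proof.* By (2) and (S3), every $y\in Q_z$ satisfies
$$\sum_{a\in L(y)}\theta_ah_a\le W,\qquad\sum_{a\in L(y)}\delta_a/\theta_a\le1.\tag{3}$$
For $x\ge1$, condition (S1) and $h_a\ge1$ give
$$\Pr\big[\max_a\xi_{z,a}/h_a>x\big]\le\sum_ae^{-xh_a}\le e^{1-x}.$$
So this maximum has mean at most 2, and $\mathbb E[V_z]\le2^{i(z)}+2W$. This proves the second inequality.

*The menu.* Condition on the valuations of all other agents. Their lists at every time are now fixed, because the covering rule does not see the outcome of deferred acceptance. Lists grow only at their ends. Hence the execution through step $t$ is a complete run of deferred acceptance on the lists present at time $t$.

Say that a bid $b$ of $z$ is *on the menu at time $t$* if it would be held at the end of step $t$ had the list of $z$ consisted of $b$ alone. The menu does not depend on $v_z$. From the creation of $z$ onward it only shrinks, since rejections are permanent.

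By Fact 2, the outcome of $z$ is at least as good as every listed bid on the menu. Conversely, suppose the outcome is a bid $b$. Then $b$ is on the menu, for otherwise an agent whose true list is $b$ alone would gain by submitting the list of $z$. So $z$ obtains its best listed bid on the menu, and obtains no bid if there is none.

Let $p_t(y)\in[0,\infty]$ be the lowest price on the menu for a server at $y$. It is nondecreasing in $t$ and independent of $v_z$. Whenever $y_t$ is defined, it maximizes $v_z(y)-p_t(y)$ over $Q_z$. By (S2), the maximizer is then almost surely unique. Put
$$u_t=\max\big\{0,\ \max_{y\in Q_z}(v_z(y)-p_t(y))\big\}.$$
This sequence is nonincreasing and lies in $[0,V_z]$.

*Leaving a label.* Fix a label $a$. Let $E_t$ be the event that $y_t$ is defined and $a\in L(y_t)$. We claim that
$$\Pr[E_t\setminus E_{t+1}]\le\theta_a^{-1}\,\mathbb E\big[(u_t-u_{t+1})\mathbf 1_{E_t}\big].\tag{4}$$

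Condition on all variables except $\xi=\theta_a\xi_{z,a}$. Write $u_t=\max\{\phi_t+\xi,\psi_t\}$. Here $\phi_t+\xi$ is the best utility among locations with label $a$, and $\psi_t$ is the maximum of zero and the utilities of the other locations. Both $\phi_t$ and $\psi_t$ are now deterministic and nonincreasing in $t$. We may assume $\phi_t>-\infty$, since otherwise $E_t$ is impossible.

Set $\mu=\phi_t+\xi-\psi_t$ and $\gamma=\phi_t-\phi_{t+1}\in[0,\infty]$. Up to a null event, $E_t=\{\mu>0\}$. Given $E_t$, memorylessness shows that $\mu$ stochastically dominates an exponential variable of mean $\theta_a$. Since $\mu>\gamma$ implies $E_{t+1}$,
$$\Pr[\text{not }E_{t+1}\mid E_t]\le1-e^{-\gamma/\theta_a}.$$
On $E_t$ we also have $u_t-u_{t+1}\ge\min\{\mu,\gamma\}$. The conditional mean of this minimum is at least $\theta_a(1-e^{-\gamma/\theta_a})$, which proves (4).

By (S2), $d(y_t,y_{t+1})$ is at most the total length of the labels in $L(y_t)\setminus L(y_{t+1})$. Multiply (4) by $\delta_a$, sum over $a$, and apply (3). The expected movement in this step is then at most $\mathbb E[u_t-u_{t+1}]$. Summing over $t$ completes the proof. ∎

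### A.3 Paying for Claims

Let $K_i$ be the number of servers that ever hold a claim from an agent of level $i$.

**Lemma 3.** *In every execution, $\sum_{i\ge1}2^iK_i\le4\sum_zV_z$.*

*Proof.* Call a server *open* until it first receives a claim, possibly from a dummy. Let $\Psi$ be the maximum weight of a matching between existing agents and open servers, where $z$ and $s\in Q_z$ are joined with weight $v_z(s)$. Initially $\Psi=0$, and it is never negative. Creating $z$ raises $\Psi$ by at most $V_z$, and nothing else raises it.

Consider the moment just before an agent $z_0$ of level $i$ claims an open server $s_0$. For each open server $s$, let $p(s)$ be the price of the bid it holds, or 0 if it holds none. For each agent $z$, let $u(z)$ be the utility of its held bid, or 0 if it has none. The held bids form a matching, so
$$\Psi\ge\sum_zu(z)+\sum_{s\text{ open}}p(s).$$

Let $s\in Q_z$ be open. The bid $(z,s,p(s)+1/n)$ has not been proposed, since $s$ holds its best offer so far. By the scheduling rule in Step 4, an agent with no held bid has proposed all its listed bids. So this bid either follows the held bid of $z$ on its list or has negative utility. In both cases,
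$$v_z(s)\le u(z)+p(s)+1/n.\tag{5}$$

Sum (5) over any matching that avoids $s_0$. This shows that once $s_0$ is no longer open, $\Psi$ is at most
$$\sum_zu(z)+\sum_{s\ne s_0\text{ open}}p(s)+\frac{n-1}n.$$
Thus $\Psi$ drops by at least $p(s_0)-(n-1)/n$. Since $u(z_0)=0$ and $v_{z_0}(s_0)\ge2^i$, inequality (5) also gives $p(s_0)\ge2^i-1/n$. The drop is therefore at least $2^i-1\ge2^{i-1}$.

The claims successively held by $s_0$ have increasing stamps, and a claim stamped $t$ comes from level $Level_t(s_0)$. These levels never increase. So $s_0$ contributes less than $2^{i+1}$ to the sum in the lemma, which is at most four times the drop in $\Psi$. ∎

### A.4 Total Cost

*Proof of Theorem 3.* Fix a point $o(C)$ in each cluster $C$. Let $o_i(r)$ be the point chosen in the level-$i$ cluster containing $r$. As vectors on $X$,
$$A_t-R_t=\sum_C\ \sum_{\substack{s\text{ provided by an}\\ \text{active supplier of }C}}\big(s-o(C)\big)\ +\ \sum_{i\ge0}\sum_{r\in U_t^i}\big(o_{i+1}(r)-o_i(r)\big).\tag{6}$$
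Indeed, the servers of level 0 cancel the requests outside $U_t^0$. By (1), the second sum telescopes to $\sum_C\sigma_t(C)\,o(C)-U_t^0$.

The cost of the algorithm is the total variation of $A_t-R_t$ in the transportation norm. Each set $U_t^i$ only grows. So by Lemma 1(d), the second sum in (6) contributes at most $\sum_i2^{i+1}|U^i|\le4c(M^*)$.

The first sum changes when an active agent changes server, which costs at most $\sum_z\mathrm{Move}(z)$ in total. It also changes by at most $2^i$ when a supplier of level $i$ enters or leaves the active set. Departures are no more numerous than activations.

Each activation in a level-$i$ cluster $C$ is caused by an increase of $\sigma_t(C)$ or by a discarded supplier. By (1) and Lemma 1(b), the increases total at most $|U^{i-1}\cap C|$. A discarded supplier never returns to $C$: an agent has exhausted its bids, and a server has passed to a claim of lower level. Writing $N_i$ for the number of level-$i$ agents, the total cost is at most
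$$4c(M^*)+\sum_z\mathrm{Move}(z)+2\sum_{i\ge1}2^i\big(|U^{i-1}|+N_i+K_i\big).$$
By Lemmas 1(d), 2 and 3, its expectation is at most $12c(M^*)+29\beta Z$. ∎

### A.5 Conversion to an Online Algorithm

Let $A'_{t-1}$ be the set of servers that the online algorithm has used so far. When $r_t$ arrives, compute $A_t$ and a cheapest perfect matching between $(A'_{t-1}\setminus A_t)+r_t$ and $A_t\setminus A'_{t-1}$. Assign $r_t$ to its partner $s$, which is unused. Then
$$d(r_t,s)+\|A'_t-A_t\|\le\|A'_{t-1}+r_t-A_t\|\le\|A'_{t-1}-A_{t-1}\|+\|A_t-A_{t-1}-r_t\|.$$
Summing over $t$ shows that the online cost is at most the reassignment cost.

### A.6 Competitive Ratio on HSTs

**Lemma 4.** *Every subset of $X$ of diameter at most $\delta$ is $O(\kappa\delta)$-searchable.*

*Proof.* Partition the set recursively into at most $2^\kappa$ parts of at most half the diameter, stopping at singletons. Make each part at depth $b\ge1$ a label, with length $2^{1-b}\delta$ and weight $b(\kappa+1)$. The labels of a point are the parts containing it.

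There are at most $2^{b\kappa}$ parts at depth $b$, so the sum in (S1) is at most $\sum_{b\ge1}e^{-b}<1$. The first depth that separates two points supplies the label required by (S2). Finally, $\sum_{b\ge1}\sqrt{2^{1-b}\delta\,b(\kappa+1)}=O(\sqrt{\kappa\delta})$. ∎

*Proof of Theorem 1.* Distances between leaves form an ultrametric. So the classes of the relation $d(x,y)\le2^i$ form a hierarchy, and $c=d$ is compatible with it.

When a request $r$ enters $U_t^{i-1}$, create an agent for it in its level-$i$ cluster, with the whole cluster as region. Assign each slot $s$ of level $i$ to the level-$i$ agent of $r(s)$. By Lemma 4 this is an $O(\log\Delta)$-covering rule. By Lemma 1(d) its size is at most $4\,\mathrm{OPT}$. Theorem 3 and Appendix A.5 complete the proof. ∎

## B A Covering Rule for General Metrics

Set $D=\lceil\log_2\kappa\rceil+1$ and $\Lambda=2^{11}\lceil\log_2k\rceil$. Then
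$$\kappa\le2^D\le4\kappa,\qquad\Lambda\ge2^{D+9}.$$
Draw the hierarchy from Fact 1, and use the compatible cost
$$c=\Lambda d+\tau.$$
Thus $\mathbb E[c(M^*)]=O(\log k)\,\mathrm{OPT}$. Let $c^*(r)$ be the $c$-cost of the edge of $M^*$ at request $r$. For every outcome of the hierarchy, we construct an $O(D)$-covering rule of size at most $8c(M^*)$.

### B.1 Regions

For $j\in\mathbb Z$, define the growth at $y$ at scale $2^j$ by
$$g_j(y)=\ln\frac{|B(y,2^{j+1})|}{|B(y,2^j)|}.$$
For a level $i\ge1$, let $J_i(y)$ be the smallest integer $J\in[i-D,i+2]$ such that
$$\sum_{j=i-D}^{J}\sqrt{2^jg_j(y)}>5\sqrt{D2^i}.\tag{7}$$
If there is none, put $J_i(y)=i+3$. Define
$$Q_i(x)=\{y\in X:\ d(x,y)\le2^{J_i(y)-3}\}.$$
The permitted distance depends on the target $y$, so points that are hard to find are included only when they are close to $x$.

**Lemma 5.** *$Q_i(x)$ is $O(D2^i)$-searchable.*

*Proof.* Let $j_0=i-D$. For each $j$, scan the points $\pi\in X$ in decreasing order of $|B(\pi,2^j)|$, and keep a point if its ball is disjoint from the balls of those already kept. Every $y$ then has a kept point $\pi_j(y)$ with
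$$d(y,\pi_j(y))\le2^{j+1},\qquad|B(\pi_j(y),2^j)|\ge|B(y,2^j)|.$$

For $y\in Q_i(x)$, let $m=J_i(y)-3\in[j_0-3,i]$. Give $y$ the following labels.

- The label $(m)$, with length $2^{i+1}$ and weight $i-m+2$.
- For each $j$ with $j_0\le j\le m$, the label $(m,j,\pi_j(y))$, with length $2^{j+3}$ and weight
$$\ln\frac{|B(x,2^{m+2})|}{|B(\pi_j(y),2^j)|}+(i-m)+(i-j)+3.$$
- *Fine labels.* The *last label* of $y$ is $(m,j_0,\pi_{j_0}(y))$ if $m\ge j_0$, and $(m)$ otherwise. The points with a given last label $a$ form a set of diameter at most $2^{j_0+2}$. Give this set fresh labels as in Lemma 4 with $\delta=2^{j_0+2}$, and add $h_a$ to each of their weights.

*(S1).* For fixed $m$ and $j$, the balls $B(\pi,2^j)$ that occur in labels are disjoint and lie in $B(x,2^{m+2})$. So all weights are at least 1, and the first two kinds of label contribute at most
$$\frac{e^{-2}}{1-e^{-1}}+\frac{e^{-3}}{(1-e^{-1})^2}<\frac12.$$
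The fine labels under $a$ contribute at most $e^{-h_a}$, so they at most double the sum.

*(S2).* Points with different values of $m$ are within $2^{i+1}$ of each other, so the label $(m)$ suffices. Suppose that $y$ and $y'$ share $m$, and let $j\in[j_0,m]$ be the largest index with $\pi_j(y)\ne\pi_j(y')$. If $j=m$, both points are within $2^m$ of $x$. Otherwise both are within $2^{j+2}$ of $\pi_{j+1}(y)$. In either case $d(y,y')\le2^{j+3}$. If no such $j$ exists, the points share their last label and a fine label suffices.

*(S3).* The label $(m)$ contributes $O(\sqrt{D2^i})$. Since $B(x,2^{m+2})\subseteq B(y,2^{m+3})$, the weight of $(m,j,\pi_j(y))$ is at most
$$\sum_{j'=j}^{m+2}g_{j'}(y)+2(i-j)+3.$$
Use subadditivity of the square root and exchange the order of summation. These labels then contribute
$$O\Big(\sum_{j'=j_0}^{m+2}\sqrt{2^{j'}g_{j'}(y)}+\sqrt{2^i}\Big)=O(\sqrt{D2^i}),$$
because $m+2=J_i(y)-1$ does not satisfy (7).

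Finally, the last label $a$ has $\delta_a\ge2^{j_0+2}$, so the fine labels contribute $O(\sqrt{\delta_ah_a}+\sqrt{2^{j_0}\kappa})$. The first term has already been bounded, and the second is at most $\sqrt{2^i}$. ∎

### B.2 The Rule

Let $C$ be a cluster of level $i\ge1$. At a given time, call a slot $s$ of $C$ *near* if $s\in Q_i(r(s))$, and *far* otherwise. The rule for $C$ has two parts.

1. When a request $r\in C$ enters $U_t^{i-1}$, create a *basic* agent for it with region $Q_i(r)\cap C$. Assign each near slot $s$ to the basic agent of $r(s)$.
2. Assign the far slots to distinct *extra* agents whose regions contain them. If this is impossible, Hall's theorem gives a set $Y$ of far slots that meets the regions of fewer than $|Y|$ extra agents of $C$. For each $s\in Y$, create a *pair* of extra agents, both with region $Q_i(s)\cap C$. Repeat until the assignment exists.

By Lemma 1(d), the basic agents contribute at most $4c(M^*)$ to the size. It remains to count the extra agents. The count will also show that the loop terminates.

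### B.3 Local Charging

We first show that the edges of $M_t^i$ can be paid for by nearby edges of $M^*$.

**Lemma 6.** *For all $t$ and $i\ge0$, the cost $c(e)$ of each edge $e\in M_t^i$ can be distributed among requests so that:*

(a) *each request $q$ receives at most $2c^*(q)$ in total;*

(b) *$e$ charges only requests that lie in its level-$i$ cluster and are within distance $9\cdot2^i/\Lambda$ of the request of $e$.*

*Proof.* Write $w=2^i$ and $M=M_t^i$. For $r\in R_t$, let $\mathrm{cur}(r)$ be the cost of its edge in $M$, or $w$ if it is unmatched. Let $\mathrm{opt}(r)=\min\{c^*(r),w\}$. Extend both functions additively to sets.

Draw an arc $r\to r'$ between requests of $R_t$ when $c^*(r)\le w$ and $M^*(r)=M(r')$. In-degrees and out-degrees are at most one, so the components are paths and cycles, possibly with a single vertex.

Let $F$ be a run of consecutive requests in a component. Modify $M$ by giving each $r\in F$ the server $M^*(r)$ if $c^*(r)\le w$, and leaving it unmatched otherwise. At most one request outside $F$ loses its server, and none does if $F$ is the whole component. By optimality of $M$,
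$$\mathrm{cur}(F)\le\mathrm{opt}(F)+w,$$
and the term $w$ can be omitted for a whole component.

Keep each component with $\mathrm{opt}<w$ as a single run. Cut every other component greedily into runs with $\mathrm{opt}\in[w,2w)$, and merge any remainder into the last run. Every run now satisfies $\mathrm{cur}(F)\le2\,\mathrm{opt}(F)$ and $\mathrm{opt}(F)<3w$.

Distribute the cost of the $M$-edge of each $r\in F$ among the requests $q\in F$, in proportion to $\mathrm{opt}(q)$. If $\mathrm{opt}(F)=0$, there is nothing to distribute. This gives (a).

An arc $r\to r'$ represents two edges of costs $\mathrm{opt}(r)$ and $\mathrm{cur}(r')$, each at most $w$. By compatibility, $F$ lies in one cluster of level $i$. Since $d\le c/\Lambda$, its diameter is at most $(\mathrm{cur}(F)+\mathrm{opt}(F))/\Lambda<9w/\Lambda$. This gives (b). ∎

### B.4 Counting the Extra Agents

For a request $q$, let
$$G_j(q)=\ln\frac{|B(q,2^{j+2})|}{|B(q,2^{j-1})|}.$$
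Then $\sum_{j\in\mathbb Z}G_j(q)\le3\ln k$. Also, $G_j(q)\ge g_j(s)$ whenever $d(q,s)\le2^{j-1}$.

For the analysis only, we give each *account* $(q,j)$ the level-$i$ capacity
$$\nu_i(q,j)=\begin{cases}\dfrac{128\,c^*(q)}{\Lambda2^j}\sqrt{\dfrac{2^jG_j(q)}{D2^i}}&\text{if }2^i\le D2^jG_j(q),\\[2mm]0&\text{otherwise.}\end{cases}$$
For fixed $(q,j)$, the nonzero terms $2^i\nu_i(q,j)$ form a geometric sequence with ratio $\sqrt2$. The largest is at most $128\,c^*(q)G_j(q)/\Lambda$. Hence
$$\sum_{i\ge1}2^i\sum_{q,j}\nu_i(q,j)\le\sum_{q,j}\frac{512\,c^*(q)G_j(q)}{\Lambda}\le c(M^*).\tag{8}$$

Fix a cluster $C$ of level $i$. For a server $s\in C$, let
$$\Gamma(s)=\{(q,j):\ q\in C,\ \ i-D\le j\le J_i(s),\ \ d(q,s)\le2^{j-4}\},$$
where $q$ ranges over the requests of the entire input. This set does not depend on time. If $(q,j)\in\Gamma(s)\cap\Gamma(s')$, then $d(s,s')\le2^{j-3}\le2^{J_i(s')-3}$. Thus
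$$\Gamma(s)\cap\Gamma(s')\ne\emptyset\quad\Longrightarrow\quad s'\in Q_i(s).\tag{9}$$

**Lemma 7.** *At any time, each far slot $s$ of $C$ can be given a nonnegative vector $f_s$ of total mass 1, supported on $\Gamma(s)$, so that $\sum_sf_s\le\nu_i$ coordinatewise.*

*Proof.* Let $w=2^i$. Apply Lemma 6 to both $M_t^{i-1}$ and $M_t^i$. Each request $q$ receives at most $4c^*(q)$ from the two matchings together.

Let $s$ be far. Then $2^{J_i(s)-3}<d(s,r(s))\le w$. So $J_i(s)\le i+2$, and (7) holds with $J=J_i(s)$.

Call $j\in[i-D,J_i(s)]$ *heavy* if $2^jg_j(s)\ge w/D$. There are at most $D+3\le4D$ indices in this range, so the others contribute at most $4\sqrt{Dw}$ to (7). Therefore
$$\sum_{j\text{ heavy}}\sqrt{\frac{2^jg_j(s)}{Dw}}>1.\tag{10}$$

For each heavy $j$, follow $P_s$ from $s$ up to its first vertex outside $B(s,2^{j-5})$. Such a vertex exists because $s$ is far. This piece of the path has $c$-cost at least $\Lambda2^{j-5}$, and each of its edges has length at most $w/\Lambda$. So the requests it charges lie in $C$, and their distance from $s$ is at most
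$$2^{j-5}+10w/\Lambda\le2^{j-4}.$$
Here we used $\Lambda\ge2^{D+9}$ and $j\ge i-D$.

Let $f_s(q,j)$ be the amount this piece charges to $q$, multiplied by
$$\frac{32}{\Lambda2^j}\sqrt{\frac{2^jg_j(s)}{Dw}}.$$
Set all other coordinates to zero. Then $f_s$ is supported on $\Gamma(s)$, and by (10) its mass is at least 1.

If $f_s(q,j)>0$, then $G_j(q)\ge g_j(s)\ge w/(D2^j)$, so the first case in the definition of $\nu_i(q,j)$ applies. The paths $P_s$ are disjoint, so for each $j$ their pieces charge $q$ at most $4c^*(q)$ in total. Hence $\sum_sf_s(q,j)\le\nu_i(q,j)$. Finally, scale each $f_s$ down to mass 1. ∎

**Lemma 8.** *Cluster $C$ creates at most $4\sum_{q\in C}\sum_j\nu_i(q,j)$ extra agents.*

*Proof.* Each pair of extra agents, created at a slot $s$, will permanently reserve mass at most 1 in the accounts $\Gamma(s)$. We maintain that the reservations never exceed the capacities $\nu_i$.

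Suppose the rule finds a set $Y$. Fewer than $|Y|/2$ existing pairs have regions that meet $Y$. By (9), only these pairs can hold reservations in $\bigcup_{s\in Y}\Gamma(s)$. So less than $|Y|/2$ mass is reserved there.

The vectors $f_s$ from Lemma 7, for $s\in Y$, have total mass $|Y|$ and together respect the capacities. In each account, decrease them by a total of at most the mass already reserved there, so that they fit in the remaining capacity. At least $|Y|/2$ mass remains. Let the new pair at $s$ reserve what is left of $f_s$.

Thus creating $2|Y|$ agents reserves at least $|Y|/2$ new mass, and the lemma follows. ∎

### B.5 Competitive Ratio

*Proof of Theorem 2.* By Lemma 5, the rule of Appendix B.2 is an $O(D)$-covering rule. By Lemma 8 and (8), the extra agents contribute at most $4c(M^*)$ to its size, so $Z\le8c(M^*)$.

Conditioned on the hierarchy, Theorem 3 and Appendix A.5 give an online algorithm of expected cost $O(D)\,c(M^*)$. Averaging over the hierarchy, the expected cost is
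$$O(D\log k)\,\mathrm{OPT}=O\big(\log k\cdot\log(2+\kappa)\big)\,\mathrm{OPT}.$$
The bound for arbitrary metrics follows from $\kappa\le\lceil\log_2k\rceil$. ∎

## C Other Related Work

Nayyar and Raghvendra [NR17] bound the ratio of a deterministic algorithm in terms of the geometry of the server set. Like Appendix B, their analysis accounts for augmenting paths scale by scale. On the line, the deterministic ratio is $O(\log n)$ [Rag18], and every randomized algorithm has ratio $\Omega(\sqrt{\log n})$ [PS23]. Our results do not narrow that gap.

When requests arrive in random order, the optimal ratio on general metrics is $\Theta(\log n)$ [Rag16]. Theorem 2 shows that, for randomized algorithms, adversarial order raises this worst-case ratio by at most a factor $O(\log\log n)$. For i.i.d. requests, constant ratios were obtained recently in [BGJ+26, FK26, FMV26].
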